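\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Aff}{{\rm Aff}}
\newcommand{\up}{\uparrow}
\newcommand{\one}{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Centered random walks on Sol]{Absolute continuity for centered random walks on the group Sol}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a random walk on $Sol$ with zero vertical drift, the role of the harmonic measure is played by two measures on the boundary: the hitting distribution of the walk conditioned to stay above a horizontal plane, and the infinite stationary measure of Babillot, Bougerol and \'Elie. We prove that both are absolutely continuous for every finitely supported centered walk with no fixed point on the boundary. No arithmetic, separation or entropy condition is needed. In particular, the result covers the simple random walk on any cocompact lattice. It holds more generally for critical affine recursions in $\R^d$. The proof compares the measure with a random Bernoulli convolution, and shows that two independent walks rarely leave gaps at the same heights.
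\end{abstract}

\maketitle

\section{Introduction}

Let $Sol$ be the space $\R^3$ with the group law
$$(z,x,y)(z',x',y')=(z+z',\,x+e^{-z}x',\,y+e^zy').$$
Its boundary consists, up to a null set, of two real lines $\partial^+Sol$ and $\partial^-Sol$, on which it acts by $\xi\mapsto x+e^{-z}\xi$ and $\xi\mapsto y+e^z\xi$. A random walk of step law $\mu$ whose vertical drift $\alpha=\E z$ is not zero converges to one of these lines. Brieussel and Tanaka \cite{BT} showed that the regularity of the limit law depends on the arithmetic of the steps. In one family of finitely supported walks it is absolutely continuous for almost every parameter. When the vertical steps are logarithms of Pisot numbers, as they are up to sign in a cocompact lattice, it can be singular at arbitrarily small speed. They asked whether absolute continuity can occur on a cocompact lattice.

This article treats the remaining case $\alpha=0$, which contains all symmetric random walks. Such a walk does not converge to the boundary, but it does once it is conditioned to stay above a horizontal plane. Moreover, each boundary line carries a stationary Radon measure, unique up to a scalar \cite{BBE}. We ask when these measures are absolutely continuous, and find that the arithmetic plays no role.

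Only the affine action matters, so we work in the group $\Aff_d=\R\ltimes\R^d$, where $g=(z,x)$ acts on $\R^d$ by $g\xi=x+e^{-z}\xi$. Call a probability measure $\mu$ on $\Aff_d$ \emph{critical} if
\begin{enumerate}
\item[(C1)] $z$ is bounded, has mean zero, and is not almost surely zero;
\item[(C2)] $\E(\log^+|x|)^{2+\varepsilon}<\infty$ for some $\varepsilon>0$;
\item[(C3)] no proper affine subspace of $\R^d$ is invariant under the support of $\mu$.
\end{enumerate}
For $d=1$, condition (C3) says that there is no common fixed point. A purely atomic measure is \emph{non-degenerate} if the semigroup generated by its atoms is a group.

\begin{theorem}\label{main}
Let $\mu$ be a critical probability measure on $\Aff_d$.

(1) The random walk conditioned to keep a positive height converges to a point of $\R^d$, whose law $\nu^\up$ is absolutely continuous.

(2) The $\mu$-stationary Radon measure $\nu$ on $\R^d$ is absolutely continuous. If $\mu$ is purely atomic and non-degenerate, then $\nu$ is equivalent to Lebesgue measure.

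(3) If $\mu$ has finite support, there is a constant $C$ with the following property. For any probability measure $\mu'\ge\mu/2$ with the same support and with drift $\alpha>0$, the harmonic measure of $\mu'$ vanishes on every Borel set of Hausdorff dimension less than $d-C\alpha$.
\end{theorem}

\begin{corollary}\label{sol}
Let $\Gamma$ be a non-abelian subgroup of $Sol$, and let $\mu$ be a finitely supported measure with zero vertical drift whose support generates $\Gamma$ as a semigroup. The $\mu$-stationary Radon measure is equivalent to Lebesgue measure on each boundary line on which $\Gamma$ has no fixed point. There is always at least one such line, and there are two if $\Gamma$ is a cocompact lattice.
\end{corollary}

Parts (1) and (2) of Theorem \ref{main} and the corollary are proved in Section \ref{abs}, and part (3) in Section \ref{small}. Thus at zero drift the analogue of the question of \cite{BT} has a positive answer for every finitely supported walk generating a lattice. We do not settle that question for $\alpha\ne0$. Part (3) says that singularity fades at a linear rate when the weights approach a centered law.

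With strict contraction there is no statement of this generality. Bernoulli convolutions are singular for Pisot parameters by Erd\H os \cite{E}, and for some other algebraic parameters by the recent work \cite{OA}. Absolute continuity is known outside small sets of parameters \cite{So,Sh,SSS}, or under conditions of separation and entropy \cite{V,KK}. For the Pisot case with contraction on average, see Br\'emont \cite{Bre}. On semisimple groups, Kaimanovich and Le Prince \cite{KLeP} conjectured singularity for finitely supported walks. Bourgain \cite{Bou} gave counterexamples on dense subgroups of $SL(2,\R)$, while for cocompact Fuchsian groups the conjecture has been proved by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}. Corollary \ref{sol} shows that symmetric walks on lattices of $Sol$ behave in the opposite way.

The measure $\nu$ is the invariant measure of the recursion $\xi_n=A_n\xi_{n-1}+B_n$ in the critical case $\E\log A=0$. Its existence and uniqueness are due to Babillot, Bougerol and \'Elie \cite{BBE}; see also \cite{Br}, and \cite{DKNP} for symmetric walks on groups of homeomorphisms. Its behavior at infinity is described in \cite{BBD}. We know of no earlier general result on its local regularity for discrete $\mu$.

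Our starting point is taken from \cite{BT}: given the vertical path, the limit point is a Bernoulli convolution in which each scale is repeated as many times as the corresponding height is visited. The conditioned walk visits height $k$ about $k$ times, which smooths the measure at that scale. However, the probability of only a few visits is of order $1/k$, and this is not summable; compare the cutpoints studied in \cite{CFR}. So we also have to average over the vertical path. We compare two independent walks, keep the first one fixed, and show that it is too costly for the second one to be sparse at the same heights. Fixing one copy in a second moment is an idea of Birkner \cite{Bi} for directed polymers. Our key estimate, Proposition \ref{chains}, is akin to the irrelevance of disorder at all temperatures for pinning models with loop exponent one \cite{AZ}.

The paper is organized as follows. Section \ref{boundary} constructs $\nu^\up$ and relates it to $\nu$. Section \ref{bern} bounds the mass of small balls in terms of numbers of visits, and Section \ref{levels} studies the heights with few visits. Sections \ref{abs} and \ref{small} contain the proof of Theorem \ref{main}. Three classical facts are recalled in an appendix.

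{\it Notation.} The letters $c,C$ denote positive constants which may change from line to line. They depend only on $\mu$ and on parameters that have been fixed. We write $B(y,r)$ for the closed Euclidean ball.

\section{Boundary behavior of centered random walks}\label{boundary}

\subsection{Random walks on the affine group}

Until Section \ref{small}, the measure $\mu$ is critical. Under $\P$, the \emph{letters} $X_j=(z_j,x_j)$ are independent of law $\mu$. The product $X_1\cdots X_n$ equals $(S_n,U_n)$, where
$$S_n=z_1+\dots+z_n,\qquad U_n=\sum_{j=1}^n x_je^{-S_{j-1}}.$$
We call $S_n$ the \emph{height}. A measure $\nu$ on $\R^d$ is \emph{stationary} if $\nu=\int g\nu\,d\mu(g)$. We use the following theorem only for its uniqueness statement.

\begin{theorem}[Babillot, Bougerol, \'Elie \cite{BBE}; see also \cite{Br}]\label{unique}
Assume that $\E(|z|+\log^+|x|)^{2+\varepsilon}<\infty$, that $z$ has mean zero and is not almost surely zero, and that the support of $\mu$ has no common fixed point. Then there is a non-zero stationary Radon measure on $\R^d$, unique up to a scalar.
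\end{theorem}

\subsection{The conditioned walk}

Let $L$ be the first time $n$ with $S_n>0$. It is finite almost surely. The reversed word $(X_L,\dots,X_1)$ is a \emph{ladder word}, that is, a word of some length $\ell$ whose heights satisfy $S_i\ge S_\ell>0$ for $1\le i\le \ell$. Its law is the restriction of $\sum_\ell\mu^{\otimes\ell}$ to the set of ladder words. Let $\P^\up$ be the law of the infinite word obtained by concatenating independent copies of it.

For $s>0$ put
$$V(s)=\sum_{\ell\ge0}\P\Big(S_\ell=\min_{0\le i\le\ell}S_i,\ S_\ell>-s\Big).$$
By Fact \ref{renewal}, $V(s)\le C(1+s)$. The next formula, due to H.~Tanaka \cite{Ta}, identifies $\P^\up$ with the walk conditioned to stay positive; see also \cite{BD}. We include the short proof.

\begin{proposition}\label{doob}
For $n\ge1$ and any non-negative function $F$ of the first $n$ letters,
\begin{equation}\label{h}
\E^\up F=\E\big[F\,\one_{\{S_1,\dots,S_n>0\}}V(S_n)\big].
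\end{equation}
\end{proposition}

\begin{proof}
A finite word is a concatenation of ladder words if and only if its heights $S_1,S_2,\dots$ are all positive. The decomposition is then unique: the cuts are the times $i$ such that $S_j>S_i$ for all later times $j$ of the word.

Consider under $\P^\up$ the event that $n'$ is the first time $\ge n$ at which a ladder word ends. On this event, the law of the first $n'$ letters is the restriction of $\mu^{\otimes n'}$ to the words with positive heights and no cut in $[n,n')$. The last condition means that $S_i\ge S_{n'}$ for $n\le i\le n'$. Summing over $n'\ge n$ gives \eqref{h}.
\end{proof}

By summing over its values, one may replace $n$ in \eqref{h} by a stopping time which is finite under both $\P$ and $\P^\up$.

\begin{proposition}\label{converge}
The series $\xi=\sum_{j\ge1}x_je^{-S_{j-1}}$ converges absolutely, $\P^\up$-a.s.
\end{proposition}

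\begin{proof}
By \eqref{h} and Fact \ref{renewal}, for each integer $k\ge0$,
$$\sum_n\P^\up\big(S_n\in[k,k+1)\big)\le C(1+k)$$
and
$$\sum_n\P^\up\big(S_n\in[k,k+1),\ \log^+|x_{n+1}|>k/2\big)\le C(1+k)\,\P(\log^+|x_1|>k/2).$$
The first bound shows that $\sum_ne^{-S_n/2}$ is finite almost surely. The second is summable in $k$ by (C2), so $|x_{n+1}|\le e^{S_n/2}$ for all but finitely many $n$.
\end{proof}

We denote by $\nu^\up$ the law of $\xi$ under $\P^\up$.

\subsection{The stationary measure}

Following the usual construction of an invariant measure from a cycle, define
\begin{equation}\label{cycle}
\nu=\E\sum_{n=0}^{L-1}(X_n\cdots X_1)\,\nu^\up .
\end{equation}
Removing the first ladder word in the definition of $\xi$ gives $\nu^\up=\E\,(X_L\cdots X_1)\nu^\up$. Since the event $\{n<L\}$ is independent of $X_{n+1}$,
$$\int g\nu\,d\mu(g)=\E\sum_{n=1}^{L}(X_n\cdots X_1)\,\nu^\up=\nu .$$
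So $\nu$ is stationary. We check in Section \ref{abs} that it is finite on compact sets.

\section{Comparison with Bernoulli convolutions}\label{bern}

\subsection{Exchanging letters}

The products $gg'$ and $g'g$ have the same vertical component. Half the difference of their translation parts is
$$u(g,g')=\tfrac12\big((1-e^{-z'})x-(1-e^{-z})x'\big).$$
We group the letters into consecutive \emph{pairs}, and the pairs into consecutive \emph{blocks} of $d$ pairs. To a block $(g_1,\dots,g_{2d})$ we attach the vectors
$$w_i=e^{-z(g_1\cdots g_{2i-2})}\,u(g_{2i-1},g_{2i}),\qquad 1\le i\le d.$$
Given $K\ge1$, the block is \emph{good} if
\begin{equation}\label{good}
\max_i|w_i|\le K\quad\text{and}\quad\max_i|\langle t,w_i\rangle|\ge|t|/K\ \text{ for all }t\in\R^d.
\end{equation}

\begin{lemma}\label{span}
For $K$ large enough, a block is good with probability $q>0$ under $\P$.
\end{lemma}

\begin{proof}
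Choose $g_0$ in the support with $z_0\ne0$. The vectors $u(g,g')$ do not depend on the choice of origin in $\R^d$, so we may put the origin at the fixed point of $g_0$. Then $u(g_0,g)$ is a fixed non-zero multiple of the translation part of $g$. The translation parts of the elements of the support span an invariant subspace, which is $\R^d$ by (C3). Hence there are $h_1,\dots,h_d$ in the support such that the vectors $w_i$ of the block $(g_0,h_1,\dots,g_0,h_d)$ form a basis. For large $K$, all nearby blocks are good.
\end{proof}

Fix such a $K$. Let $D$ be a bound for $|z|$ and put $\Delta=2dD+1$. The $k$-th \emph{level} is the interval $I_k=[k\Delta,(k+1)\Delta)$. The heights $Y_j=S_{2dj}$ at the ends of blocks form a random walk whose steps are smaller than $\Delta$ in absolute value, so it cannot jump over a level. For $k\ge1$, let
$$n(k)=\text{the number of good blocks that start at a height in }I_k .$$

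Given an infinite word $\omega$, consider the pairs that belong to a block starting at a height $\ge\Delta$. In each of them, independently and with probability $1/2$, exchange the two letters. Let $\nu_\omega$ be the law of the value of $\xi$ for the new word. Exchanges do not affect the heights at even times. Therefore $\nu_\omega$ is a Bernoulli convolution, namely the law of
\begin{equation}\label{rademacher}
y_0+\sum_j\pm v_j,\qquad v_j=e^{-S_{2j-2}}\,u(X_{2j-1},X_{2j}),
\end{equation}
where $y_0$ depends only on $\omega$, the sum runs over the pairs just described, and the signs are independent and fair. The series converges absolutely by Proposition \ref{converge}. Disintegrations of this kind are standard for inhomogeneous self-similar measures \cite{SSS}.

\begin{lemma}\label{mixture}
We have $\nu^\up=\E^\up\nu_\omega$.
\end{lemma}

\begin{proof}
Fix the outcome of all coin tosses. The resulting map on words of $j$ blocks is an involution which preserves $\mu^{\otimes 2dj}$ and the heights $Y_1,\dots,Y_j$. In a block starting at a height $\ge\Delta$, all heights are positive whatever the order of the letters. So the map also preserves the density in \eqref{h}. It follows that it preserves $\P^\up$.
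\end{proof}

\subsection{Small balls}

Put $r_k=e^{(k-1)\Delta}/(2K)$. The following lemma is a variant of the counting argument of Erd\H os and Kahane (see \cite{PSS}). It uses no information on the vectors other than their size.

\begin{lemma}\label{ball}
There are constants $C_0\ge1$ and $0<\gamma\le1$, depending only on $d$, $K$ and $\Delta$, with the following property. Let $\kappa$ be the law of a convergent series $y_0+\sum\pm v_j$ with independent fair signs. Suppose that the family $(v_j)$ contains pairwise disjoint $d$-tuples, of which, for each $k\ge1$, exactly $n(k)$ have been assigned to level $k$ and have the form $e^{-s}(w_1,\dots,w_d)$, with $s\in I_k$ and $(w_i)$ satisfying \eqref{good}. Then for all $y\in\R^d$ and $m\ge1$,
$$\kappa\big(B(y,1/r_m)\big)\le C\,r_m^{-d}\prod_{1\le k<m}\big(1+C_0e^{-\gamma n(k)}\big).$$
\end{lemma}

\begin{proof}
Let $\varphi_k(t)$ be the product of $|\cos\langle t,v\rangle|$ over the vectors $v$ of the tuples assigned to level $k$. Then $|\widehat\kappa|\le\prod_k\varphi_k$.

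Suppose that $r_k\le|t-t'|\le2r_{k+1}$. By \eqref{good}, each tuple of level $k$ contains a vector $v$ with
$$e^{-2\Delta}/(2K^2)\le|\langle t-t',v\rangle|\le1 .$$
Since $|\cos a\cos b|\le\frac12(1+|\cos(a-b)|)$, there is $\gamma\in(0,1]$ such that
\begin{equation}\label{two}
\varphi_k(t)\,\varphi_k(t')\le e^{-2\gamma n(k)}.
\end{equation}

Let $J_k$ be the supremum of $\int_B\prod_{1\le i<k}\varphi_i$ over the balls $B$ of radius $r_k$. Take a ball $B'$ of radius $r_{k+1}$. By \eqref{two}, any two points of $B'$ at which $\varphi_k>e^{-\gamma n(k)}$ are at distance less than $r_k$. So these points lie in a single ball of radius $r_k$. The rest of $B'$ is covered by $C_0$ balls of radius $r_k$, where $C_0$ depends only on $d$ and $\Delta$. Hence
$$J_{k+1}\le\big(1+C_0e^{-\gamma n(k)}\big)J_k .$$
As $J_1$ is a constant, the lemma follows from Fact \ref{esseen}.
\end{proof}

\section{Levels with few visits}\label{levels}

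\subsection{Joint estimates}

For $k\ge1$, let $\sigma_k$ be the first time $j$ with $Y_j\ge k\Delta$. Then $Y_{\sigma_k}\in I_k$. For $g\ge1$, let $n(k,g)\le n(k)$ be the number of good blocks that start in $I_k$ at a time in $[\sigma_k,\sigma_{k+g})$. It is determined by the first $\sigma_{k+g}$ blocks.

Let $\pi_g$ be the supremum, over starting points in $[0,\Delta)$, of the probability that the unconditioned walk $Y$ reaches $[(g-1)\Delta,\infty)$ before $(-\infty,0)$. Since $Y$ is centered with steps smaller than $\Delta$, optional stopping gives
\begin{equation}\label{ruin}
\pi_g\le 2/g .
\end{equation}

\begin{lemma}\label{onelevel}
For $0<\theta\le1$, the conditional expectation of $e^{-\theta n(k,g)}$ under $\P$, given the first $\sigma_k$ blocks, is at most $2\pi_g/(q\theta)$.
\end{lemma}

\begin{proof}
Number the visits of $Y$ to $I_k$ from time $\sigma_k$ on, and let $G_i$ be the number of good blocks among those starting at the first $i$ visits. Each such block is good with probability $q$, independently of the past. So
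$$\E\big[e^{-\theta G_i};\text{ there is an $i$-th visit}\big]\le\big(1-q(1-e^{-\theta})\big)^i\le(1-q\theta/2)^i,$$
where all expectations are conditional on the first $\sigma_k$ blocks.

Suppose the $i$-th visit is the last one before $\sigma_{k+g}$. Since $Y$ cannot jump over $I_k$, the block starting at this visit ends in $I_{k+1}$, and the walk then reaches $(k+g)\Delta$ before going below $(k+1)\Delta$. Given the word up to the end of that block, this has probability at most $\pi_g$. Now sum over $i\ge1$.
\end{proof}

A \emph{chain} is a finite non-empty sequence of integers $1\le k_1<\dots<k_j$. Its \emph{gaps} are the numbers $k_i-k_{i-1}$ for $1\le i\le j$, where $k_0=0$.

\begin{proposition}\label{joint}
There is $C_1\ge1$ such that, for any chain and any $0<\theta\le1$,
\begin{equation}\label{H}
\E^\up\prod_{i=1}^je^{-\theta n(k_i)}\le\prod_{i=1}^j\frac{C_1}{\theta\,(k_i-k_{i-1})}.
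\end{equation}
\end{proposition}

\begin{proof}
Put $k_{j+1}=2k_j$, and replace each $n(k_i)$ by the smaller number $n(k_i,k_{i+1}-k_i)$. Apply \eqref{h} at the end of the first $\sigma_{k_{j+1}}$ blocks. There the factor $V$ is at most $Ck_j$. From the positivity condition we keep only that $Y_1,\dots,Y_{\sigma_{k_1}}$ are positive. By optional stopping, this event has probability at most $1/k_1$. Conditioning successively at the times $\sigma_{k_j},\dots,\sigma_{k_1}$, and using Lemma \ref{onelevel} and \eqref{ruin}, we bound the left side of \eqref{H} by
$$Ck_j\cdot\frac1{k_1}\prod_{i=1}^j\frac{4}{q\theta\,(k_{i+1}-k_i)}.$$
The factor $k_j$ cancels with $k_{j+1}-k_j$.
\end{proof}

\begin{corollary}\label{mass}
For $0<\theta\le1$ there is $c>0$ such that, for all real $m\ge3$ and $u>0$,
$$\P^\up\Big(\sum_{1\le k\le m}e^{-\theta n(k)}>u\log m\Big)\le2e^{-cu}.$$
\end{corollary}

\begin{proof}
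Let $t=\theta/(4C_1\log m)$. Expanding the product and using \eqref{H},
$$\E^\up\prod_{1\le k\le m}\big(1+te^{-\theta n(k)}\big)\le\sum_{j\ge0}\Big(\frac{tC_1}{\theta}(1+\log m)\Big)^j\le2 .$$
Since $1+v\ge e^{v/2}$ on $[0,1]$, Markov's inequality gives the result.
\end{proof}

\subsection{Sums over chains}

The next proposition is the main step. The constant $M$ in it is arbitrary, so the sum may have infinite expectation.

\begin{proposition}\label{chains}
For any $M\ge1$ and $0<\gamma\le1$, the sum over all chains
$$Z=\sum_{j\ge1}\ \sum_{k_1<\dots<k_j}\ \prod_{i=1}^j\frac{Me^{-\gamma n(k_i)}}{k_i-k_{i-1}}$$
is finite, $\P^\up$-a.s.
\end{proposition}

\begin{proof}
For a large integer $a$ put
$$T=2^a,\qquad A=a^{1/4},$$
and let $Z_a$ be the contribution of the chains with $e^{T/2}<k_j\le e^T$. It suffices to show that $\sum_aZ_a<\infty$ almost surely.

\smallskip
\emph{Step 1: two almost sure bounds.} By Corollary \ref{mass}, the inequality
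\begin{equation}\label{N}
N:=\sum_{1\le k\le e^T}e^{-\gamma n(k)/2}\le AT
\end{equation}
fails with probability at most $2e^{-cA}$.

Let $W$ be the set of levels $1\le k\le e^T$ with $n(k)\le A$. By \eqref{H} with $\theta=1/A$,
\begin{equation}\label{W}
\P^\up(k_1,\dots,k_j\in W)\le\prod_{i=1}^j\frac{eC_1A}{k_i-k_{i-1}}.
\end{equation}
Let $\mathcal X$ be the set of powers of two in $[a,T^{1/2}]$. For large $a$ it has between $a/3$ and $a$ elements. Call $k\in W$ \emph{crowded} if, for some $x\in\mathcal X$, the interval $(k,k+e^x]$ contains at least $A^2x$ points of $W$.

Fix $x\in\mathcal X$ and put $t=1/(4eC_1Ax)$. Expanding over the subsets of $W\cap(k,k+e^x]$ and using \eqref{W},
$$\E^\up\Big[\one_{\{k\in W\}}(1+t)^{|W\cap(k,k+e^x]|}\Big]\le\frac{eC_1A}{k}\sum_{j\ge0}\big(t\,eC_1A\,(1+x)\big)^j\le\frac{2eC_1A}{k}.$$
Since $(1+t)^{A^2x}\ge e^{cA}$, the level $k$ is crowded with probability at most $CaAe^{-cA}/k$. The expected number of crowded levels is therefore at most $CA^5Te^{-cA}$. By Markov's inequality, the statement
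\begin{equation}\label{few}
\text{there are at most $T/(4A)$ crowded levels}
\end{equation}
fails with probability at most $CA^6e^{-cA}$.

These failure probabilities are summable in $a$. So almost surely \eqref{N} and \eqref{few} hold for all large $a$. From now on $a$ is large and both hold.

\smallskip
\emph{Step 2: long chains are costly.} Define the \emph{cost} of a chain as
$$\Phi=\sum_{i=1}^j\Big(\frac\gamma2\,n(k_i)+\log\big(2(k_i-k_{i-1})\big)\Big).$$
For positive integers $g,g'$ we have $2(g+g')\le(2g)(2g')$. So deleting points from a chain does not increase its cost. We claim that every chain in $[1,e^T]$ with $j\ge T/A$ points satisfies
\begin{equation}\label{cost}
\Phi\ge cAj .
\end{equation}

If at least $j/4$ of its points lie outside $W$, then $\Phi\ge\gamma Aj/8$. Otherwise delete the points outside $W$. By \eqref{few}, at least $j/2$ of the remaining points are not crowded.

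Fix $x\in\mathcal X$ and let $s=\lceil A^2x\rceil$. For large $a$ we have $s\le2A^2x$, $s\le e^{x/2}$ and $s\le j/4$. So at least $j/4$ uncrowded points of the reduced chain have $s$ successors in it. For such a point, the next $s$ gaps add up to more than $e^x$, and one of them exceeds $e^{x/2}$. A given gap is counted in this way at most $s$ times. Hence at least $j/(8A^2x)$ gaps of the reduced chain exceed $e^{x/2}$.

Because $\mathcal X$ consists of powers of two, every gap $g$ satisfies
$$\log g\ge\sum_{x\in\mathcal X:\ e^{x/2}<g}\frac x4 .$$
Summing over the gaps of the reduced chain,
$$\Phi\ge\sum_{x\in\mathcal X}\frac x4\cdot\frac{j}{8A^2x}\ge\frac{aj}{96A^2}=\frac{A^2j}{96}.$$
This proves \eqref{cost}.

\smallskip
\emph{Step 3: summation.} The term of $Z$ indexed by a chain equals
$$(2M)^je^{-\Phi}\prod_{i=1}^je^{-\gamma n(k_i)/2}.$$
By \eqref{N}, the sum of the last product over all chains of $j$ points in $[1,e^T]$ is at most $N^j/j!\le(eAT/j)^j$.

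By \eqref{cost}, the chains with $j\ge T/A$ contribute to $Z_a$ at most
$$\sum_{j\ge T/A}\big(2MeA^2e^{-cA}\big)^j\le2^{1-T/A}.$$
For the other chains we use $\Phi\ge\log(2k_j)\ge T/2$. The function $j\mapsto(2MeAT/j)^j$ increases on $[1,T/A]$, so they contribute at most
$$e^{-T/2}\,\frac TA\,\big(2MeA^2\big)^{T/A}\le e^{-T/4}.$$
Both bounds are summable in $a$.
\end{proof}

\section{Absolute continuity of harmonic measures}\label{abs}

\subsection{The conditioned walk}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Convergence is Proposition \ref{converge}. Let $\omega,\omega'$ be independent words of law $\P^\up$, with counts $n(k)$ and $n'(k)$. Given both words, let $\xi,\xi'$ be independent with laws $\nu_\omega,\nu_{\omega'}$. By \eqref{rademacher}, the difference $\xi-\xi'$ satisfies the hypothesis of Lemma \ref{ball} with counts $n(k)+n'(k)$.

Keep $\omega$ fixed, and write $\E'$ for the expectation over $\omega'$. By Lemmas \ref{mixture} and \ref{ball},
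$$r_m^d\int\nu^\up\big(B(y,1/r_m)\big)\,d\nu_\omega(y)\le C\,\E'\prod_{1\le k<m}\big(1+C_0e^{-\gamma n(k)}e^{-\gamma n'(k)}\big).$$
Expand the product as a sum over chains, and apply Proposition \ref{joint} to $\omega'$. The right side is then at most $C(1+Z(\omega))$, where $Z$ is the sum of Proposition \ref{chains} with $M=C_0C_1/\gamma$. This bound does not depend on $m$, and it is finite for almost every $\omega$.

By Fatou's lemma, for almost every $\omega$ and $\nu_\omega$-almost every $y$,
$$\liminf_{m\to\infty}r_m^d\,\nu^\up\big(B(y,1/r_m)\big)<\infty .$$
By Lemma \ref{mixture}, this holds for $\nu^\up$-almost every $y$. Fact \ref{differentiation} shows that $\nu^\up$ is absolutely continuous.
\end{proof}

\subsection{The stationary measure}

\begin{proof}[Proof of Theorem \ref{main} (2)]
The stationary measure $\nu$ defined by \eqref{cycle} is an integral of affine images of $\nu^\up$. So it vanishes on Lebesgue null sets. By Theorem \ref{unique}, it remains for the first assertion to show that $\nu$ is finite on balls.

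Put $Q(r)=\sup_y\nu^\up(B(y,r))$. Lemmas \ref{mixture} and \ref{ball} give
$$Q(1/r_m)\le\E^\up\min\Big\{1,\ Cr_m^{-d}\exp\Big(C_0\sum_{1\le k\le m}e^{-\gamma n(k)}\Big)\Big\}.$$
By Corollary \ref{mass}, the argument of the exponential exceeds $d\Delta m/2$ with probability at most $2e^{-cm/\log m}$. Hence $Q(1/r_m)\le Ce^{-cm/\log m}$ for $m\ge3$, and $\sum_{k\ge0}Q(Re^{-k})<\infty$ for every $R>0$.

The preimage of $B(0,R)$ under $X_n\cdots X_1$ is a ball of radius $Re^{S_n}$, and $n<L$ means that $S_1,\dots,S_n\le0$. By Fact \ref{renewal},
$$\nu\big(B(0,R)\big)\le\sum_{n\ge0}\E\big[\one_{\{n<L\}}Q(Re^{S_n})\big]\le C\sum_{k\ge0}Q(Re^{-k})<\infty .$$

Suppose now that $\mu$ is purely atomic and non-degenerate, and let $\Gamma$ be the group generated by its atoms. Stationarity gives $g\nu\ll\nu$ for every atom $g$, hence for every $g\in\Gamma$. So the set where the density of $\nu$ is positive is $\Gamma$-invariant up to a null set.

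The element $gg'(g'g)^{-1}$ is the translation by $2u(g,g')$. As in Lemma \ref{span}, these vectors span $\R^d$ when $g,g'$ range over the atoms. Conjugating by the powers of an element with $z\ne0$, we see that $\Gamma$ contains a dense group of translations. Such a group acts ergodically for Lebesgue measure, so the density is positive almost everywhere.
\end{proof}

\subsection{Subgroups and cocompact lattices of $Sol$}

\begin{proof}[Proof of Corollary \ref{sol}]
Since $\Gamma$ is not abelian, it is not contained in the plane $\{z=0\}$. The maps $(z,x,y)\mapsto(z,x)$ and $(z,x,y)\mapsto(-z,y)$ are homomorphisms to $\Aff_1$, which give the actions on the two boundary lines. If $\Gamma$ has no fixed point on a line, the corresponding image of $\mu$ is critical and non-degenerate, and Theorem \ref{main} (2) applies.

If $\Gamma$ fixed a point on each line, it would be conjugate to a subgroup of the abelian group $\{x=y=0\}$. Finally, $Sol$ acts transitively on each line, so the stabilizer of a point is not cocompact and contains no cocompact lattice.
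\end{proof}

\begin{remark}
No uniform $L^p$ bound on the density is possible. Let $g$ be an atom of $\mu$ with $z>0$ and fixed point $y$. Stationarity gives
$$\nu\big(B(y,Re^{-mz})\big)\ge\mu(g)^m\,\nu\big(B(y,R)\big).$$
By H\"older's inequality, the density is not locally in $L^p$ if $\mu(g)>e^{-zd(1-1/p)}$. Given $p>1$, this happens on every cocompact lattice of $Sol$ for a symmetric measure of the form $\frac12\mu+\frac14(\delta_{g^l}+\delta_{g^{-l}})$ with $l$ large.
\end{remark}

\section{The case of small speed}\label{small}

\begin{proof}[Proof of Theorem \ref{main} (3)]
In this proof $\P$ refers to the unconditioned walk of law $\mu'$. The constants $K$, $\Delta$, $C_0$, $\gamma$, and a lower bound for $q$, can be chosen independently of $\mu'$. Exchanging letters preserves $\P$, so the harmonic measure of $\mu'$ equals $\E\nu_\omega$. The proof of Lemma \ref{onelevel} uses only that the times $\sigma_k$ are finite, so that lemma still applies. By enlarging the constant in the statement, we may assume that $\alpha$ is small.

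The step $Y_1$ has mean $2d\alpha$, satisfies $|Y_1|\le\Delta$, and has second moment bounded below. Put $\beta=C_2\alpha$. For a large constant $C_2$ and small $\alpha$, we have $\beta\Delta\le1$ and
$$\E e^{-\beta Y_1}\ge1-2d\alpha\beta+\frac{\beta^2}{2e}\,\E Y_1^2\ge1 .$$
Thus $e^{-\beta Y_j}$ is a submartingale, and optional stopping gives
$$\pi_g\le\frac{1-e^{-2\beta\Delta}}{1-e^{-\beta g\Delta}}.$$
Take $g=\lceil1/(\beta\Delta)\rceil$, so that $\pi_g\le C\alpha$.

By Lemma \ref{onelevel}, the conditional expectation of $e^{-\gamma n(k,g)}$ given the first $\sigma_k$ blocks is at most $C\alpha$. This variable is determined by the first $\sigma_{k+g}$ blocks. Apply the strong law for bounded martingale differences along each residue class of $k$ modulo $g$. We obtain, almost surely,
$$\limsup_{m\to\infty}\frac1m\sum_{1\le k<m}e^{-\gamma n(k)}\le C\alpha .$$
By Lemma \ref{ball}, for almost every $\omega$ we have $\sup_y\nu_\omega(B(y,r))\le r^{d-C\alpha}$ for all small $r$, with a larger constant $C$. Hence $\nu_\omega$ vanishes on Borel sets of Hausdorff dimension less than $d-C\alpha$, and so does $\E\nu_\omega$.
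\end{proof}

The singular examples of \cite[Theorem 6.1]{BT} allow any positive drift on a fixed support. So the harmonic measure in Theorem \ref{main} (3) need not be absolutely continuous, however small $\alpha$ is.

The boundedness of the vertical steps was used to ensure that the walk cannot jump over a level. With heavy tails it can skip long runs of levels, and our proof does not apply.

\begin{question}
Which moment condition on the vertical steps can replace their boundedness in Theorem \ref{main} (2)? Is a finite third moment enough?
\end{question}

\section{Appendix: Classical facts}

\subsection{About random walks on the line}

\begin{fact}\label{renewal}
Let $S_n$ be a centered random walk with bounded steps which are not almost surely zero. Then $\limsup S_n=+\infty$ almost surely. Moreover, the sums
$$\sum_n\P(S_1,\dots,S_n>0,\ S_n\in I),\qquad\sum_n\P(S_1,\dots,S_n\le0,\ S_n\in I),$$
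$$\sum_n\P\Big(S_n=\min_{0\le i\le n}S_i,\ S_n\in I\Big)$$
are bounded uniformly over the intervals $I$ of length one.
\end{fact}

By the duality lemma, these sums are renewal measures of ladder height processes; see \cite[Chapters XI and XII]{Fe}.

\subsection{About measures on $\R^d$}

Write $\widehat\kappa(t)=\int e^{i\langle t,y\rangle}d\kappa(y)$.

\begin{fact}[Esseen; see {\cite[Lemma 7.17]{TV}}]\label{esseen}
There is a constant $C$, depending only on $d$, such that for every probability measure $\kappa$ on $\R^d$, every $y$ and every $r>0$,
$$\kappa\big(B(y,1/r)\big)\le C\,r^{-d}\int_{|t|\le r}|\widehat\kappa(t)|\,dt .$$
\end{fact}

\begin{fact}[{\cite[Theorem 2.12]{Ma}}]\label{differentiation}
A finite measure $\kappa$ on $\R^d$ is absolutely continuous if and only if $\liminf_{r\to0}r^{-d}\kappa(B(y,r))<\infty$ for $\kappa$-almost every $y$.
\end{fact}

\end{document}
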